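\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
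\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\bs}{\smallsetminus}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cob}{Cob}
\DeclareMathOperator{\Fam}{Fam}
\DeclareMathOperator{\Perm}{Perm}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{The $K$-theory of varieties modulo the affine line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We determine the cofiber of multiplication by the affine line on the
  $K$-theory spectrum of varieties over a field of characteristic zero: it is
  the suspension spectrum of the groupoid of stable birational types.  This
  extends the theorem of Larsen and Lunts to all higher $K$-groups.  It follows
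  from a lift of Bittner's duality to $E_\infty$-ring spectra, which we obtain
  by presenting a localization of the spectrum in terms of smooth proper
  varieties with torus actions.
\end{abstract}

\maketitle

\section*{Introduction}

The Grothendieck ring of varieties $K_0(\Var_k)$ receives the universal
invariant of $k$-varieties which is additive under cutting along closed
subvarieties.  Its definition gives little help in deciding whether two classes
are equal.  When $k$ has characteristic zero, as we assume throughout, two
theorems supply much of what is known about its structure.  Write $\LL$ for the
class of the affine line.  Larsen and Lunts \cite{LL} proved that
\[K_0(\Var_k)/(\LL) \cong \Z[SB],\]
where $SB$ is the set of stable birational classes of irreducible varieties.
Bittner \cite{Bit} gave a presentation of $K_0(\Var_k)$ by smooth proper
varieties, and deduced that $K_0(\Var_k)[\LL^{-1}]$ has a duality involution.

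Zakharevich \cite{Z-ass} constructed a spectrum $K(\Var_k)$ whose $\pi_0$ is the
Grothendieck ring, and the product of varieties makes it an $E_\infty$-ring
\cite{Cam,Z-ring}.  Its higher homotopy groups see automorphisms.  For every
variety $X$ there is a map $\Sigma^\infty_+B\Aut(X)\to K(\Var_k)$, so that, for
instance, each $\varphi\in\Aut(X)$ has a class $[X,\varphi]\in K_1(\Var_k)$.

These groups have been approached in two ways.  The first is to lift a motivic
measure to a map of spectra and use it to detect particular classes
\cite{CWZ,BGN,Z-ring}.  Over finite fields, \cite{Z-ring} finds in this way
classes which are not \textsl{permutative}, that is, which do not lie in the
subgroup
\[\Perm_n = K_0(\Var_k)\cdot\pi_n\Sph\subseteq K_n(\Var_k).\]
The second is to filter by dimension.  In \cite{Z-ann} Zakharevich computes the
graded pieces of this filtration and introduces the cofiber $K(\Var_k)/\LL$ of
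multiplication by $\LL$.  She recovers the theorem of Larsen and Lunts from its
$\pi_0$ and uses its $\pi_1$ to study the annihilator of $\LL$, which is nonzero
by work of Borisov \cite{Bor}.

To our knowledge neither of the two structure theorems has been extended to the
higher groups.  Both rest on weak factorization \cite{AKMW}, which says that two
smooth proper models of a field are joined by some chain of blowups.  To lift
them to spectra one must also compare two such chains, compare the comparisons,
and so on.  In this paper we extend both theorems.

For an irreducible variety $X$, let
\[\Bir^\st(X)=\colim_r\ \Bir(X\times\A^r)\]
be its stable birational automorphism group, regarded as a discrete group.

\begin{maintheorem}[Theorem~\ref{thm:LL}]\label{main:LL}
  There is an equivalence of spectra
  \[K(\Var_k)/\LL\ \simeq\ \bigvee_{[X]\in SB}\Sigma^\infty_+B\Bir^\st(X).\]
  The resulting map from $K(\Var_k)$ to the right-hand side is a map of
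  $E_\infty$-rings.  For $W$ smooth, proper and connected, its restriction to
  $\Sigma^\infty_+B\Aut(W)$ is induced by the inclusion
  $\Aut(W)\to\Bir^\st(W)$.
\end{maintheorem}

The summand indexed by a point comes from the stable Cremona group.  Szymik
\cite{Szy}, using the invariants of Lin and Shinder \cite{LS}, showed that this
group has nonzero rational homology in degree one.
Theorem~\ref{main:LL} describes the non-permutative part of every $K$-group
modulo $\LL$, together with the kernel of $\LL$.

\begin{maincorollary}[Corollary~\ref{cor:exact}]\label{main:exact}
  For each $n\geq1$ there is an exact sequence
  \[0\to\frac{K_n(\Var_k)}{\LL K_n(\Var_k)+\Perm_n}\to
    \bigoplus_{[X]\in SB}\pi_n^s B\Bir^\st(X)\to
    \ker\big(\LL\colon K_{n-1}(\Var_k)\to K_{n-1}(\Var_k)\big)\to0,\]
  where $\pi_n^s$ is reduced stable homotopy.  For $n=1$ the middle term is the
  sum of the abelianizations of the groups $\Bir^\st(X)$, and the last term is
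  the annihilator of $\LL$ in the Grothendieck ring.
\end{maincorollary}

We deduce Theorem~\ref{main:LL} from a duality theorem.  Let $\Var_k^{(n)}$
consist of the varieties of dimension at most $n$, and consider the graded ring
spectrum
\[R=\bigvee_{n\geq0}K(\Var_k^{(n)}).\]
In degree one it has two distinguished classes, the point $\tau$ and the affine
line $\LL$.  Let $R_\loc$ be obtained by inverting $\LL^i-\tau^i$ for all
$i\geq1$.  Neither $\tau$ nor $\LL$ is inverted, so birational information is
retained.

\begin{maintheorem}[Theorem~\ref{thm:dual}]\label{main:dual}
  The graded $E_\infty$-ring $R_\loc$ has an involution which exchanges $\tau$
  and $\LL$ and fixes every smooth proper variety together with its
  automorphisms.
\end{maintheorem}

The ring $\pi_0R$ was introduced by Nicaise and Ottem \cite{NO}.  Burke
\cite{Bur} constructed such an involution on $\pi_0R$, with no localization,
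from Bittner's presentation.  He also observed that it implies the theorem of
Larsen and Lunts, and our deduction of Theorem~\ref{main:LL} follows his.  For
$E_\infty$-rings the localization cannot be omitted; see
Remark~\ref{rem:necessary}.

The main work is to find a replacement for Bittner's presentation.  We use torus
actions in place of blowups.  If $\Gm$ acts on a smooth proper variety $W$, the
Bia\l ynicki-Birula decomposition gives
\[[W]=\sum_F\LL^{n^+(F)}\tau^{n^-(F)}[F],\]
where $F$ runs over the components of the fixed locus and $n^\pm(F)$ counts the
positive and negative normal weights.  Inverting the action exchanges $\LL$ and
$\tau$.  We show that these relations, with higher relations coming from tori of
higher rank, present the whole spectrum.

\begin{maintheorem}[Theorem~\ref{thm:presentation}]\label{main:pres}
  Let $\Pi$ be the simplicial $\Sph[x,y]$-algebra of Definition~\ref{def:Pi},
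  whose $p$-simplices are smooth proper varieties with $p$ compatible actions of
  $\Gm$.  After inverting $x^i-y^i$ for all $i\geq1$, it is equivalent to
  $R_\loc$, with $x$ corresponding to $\LL$ and $y$ to $\tau$.
\end{maintheorem}

The geometric input is that the smooth proper models of a variety form a
contractible space once they are joined by torus-equivariant models of its
products with $(\PP^1)^r$.  For $r=1$ these are the compactified birational
cobordisms of Morelli and W\l odarczyk \cite{Mor,Wlo,AKMW}.  The proof needs
equivariant completion and resolution of singularities, but not weak
factorization.

\subsection*{Organization}
The applications come first.  Section~\ref{sec:review} sets up the spectra and
states the presentation precisely, and Section~\ref{sec:apps} derives
Theorem~\ref{main:LL}, Corollary~\ref{main:exact} and Theorem~\ref{main:dual}
from it.  The remaining sections prove the presentation.
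Section~\ref{sec:technical} collects facts about torus actions and fans.
Section~\ref{sec:cones} constructs a ring $Q$ receiving maps from both $\Pi$ and
$R$, and compares it with $R$.  Section~\ref{sec:cob} proves the contractibility
statement, and Section~\ref{sec:compare} uses it to compare $Q$ with $\Pi$.

\section{A quick run-down of the spectra}\label{sec:review}

A variety is a reduced separated scheme of finite type over $k$, and all tori are
split.  Colimits of spaces and spectra are homotopy colimits.  We identify a
category with its nerve and a simplicial spectrum with its realization.

For a symmetric monoidal category $\C$, let $K(\C)$ be the connective spectrum
obtained by group completion.  We use three standard facts (see \cite{GGN}).
The functor $K$ preserves colimits of $E_\infty$-spaces.  A second symmetric
monoidal structure which distributes over the first makes $K(\C)$ an
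$E_\infty$-ring, functorially.  Finally, if $\Fam(\mathcal A)$ is the groupoid of
finite formal sums of objects of a groupoid $\mathcal A$, then
$K(\Fam(\mathcal A))\simeq\Sigma^\infty_+\mathcal A$.

A \textsl{piecewise isomorphism} consists of isomorphisms between the strata of
two finite stratifications, and is taken up to refinement.  Varieties and
piecewise isomorphisms form a symmetric monoidal groupoid under disjoint union,
whose $K$-theory is $K(\Var_k)$.  Indeed, the category $\mathcal W(\Var_k)$ of
\cite{Z-ass} maps to this groupoid, and the comma categories are cofiltered
because stratifications have common refinements.

We also use such groupoids for varieties carrying a structure which restricts to
strata, such as a torsor.  If a torus acts, strata are required to be invariant.
The \textsl{germ} at the generic point of an invariant irreducible subvariety is
the system of restrictions to its dense invariant open subsets.  The following
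is the form of Zakharevich's localization theorem \cite[Theorem D]{Z-ass} that we
need.

\begin{lemma}\label{lem:cofiber}
  Let $\C$ be such a groupoid.  Suppose that finitely many of these generic
  points are marked in each object, compatibly with piecewise isomorphisms and
  with passage to strata.  Let $\D\subseteq\C$ consist of the objects with no
  marked point, and let $\mathcal A$ be the groupoid of germs at marked points.
  Then the functor $\C\to\Fam(\mathcal A)$ induces an equivalence
  $K(\C)/K(\D)\simeq\Sigma^\infty_+\mathcal A$.
\end{lemma}

\begin{proof}
  The cofiber is the $K$-theory of the bar construction $B(*,\D,\C)$.  This is
  the nerve of the category with the objects of $\C$ whose morphisms are the
  piecewise embeddings with complement in $\D$.  Its functor to
  $\Fam(\mathcal A)$ has cofiltered comma categories: a finite sum of germs has
  a representative with no other marked points, two representatives have a
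  common subobject, and two embeddings which agree on germs agree on a smaller
  representative.  Apply Quillen's Theorem A.
\end{proof}

\begin{definition}
  Let $R$ be the $K$-theory of the groupoid of finite sums of symbols $[X]_n$
  with $\dim X\leq n$.  Morphisms are piecewise isomorphisms in each degree $n$,
  and $[X]_n[Y]_{n'}=[X\times Y]_{n+n'}$.  Put $\tau=[\Spec k]_1$ and
  $\LL=[\A^1]_1$.
\end{definition}

Write $\Sph[y]=\Sigma^\infty_+\NN$, and similarly $\Sph[x]$ and $\Sph[x,y]$, with
$x$ and $y$ in degree one.  The objects $[\Spec k]_n$ make $R$ a graded
$E_\infty$-algebra over $\Sph[y]$, with $y$ acting as $\tau$.  Let
$\mathcal B_n$ be the groupoid of irreducible $n$-dimensional varieties and
birational maps.  There are equivalences of $E_\infty$-rings
\begin{equation}\label{eq:ends}
  R[\tau^{-1}]_0\simeq K(\Var_k)\qquad\text{and}\qquad
  R/\tau=R\wedge_{\Sph[y]}\Sph\simeq\bigvee_n\Sigma^\infty_+\mathcal B_n .
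\end{equation}
The first holds because $K$ commutes with filtered colimits.  The second is
induced by the multiplicative functor taking $[X]_n$ to the sum of its
$n$-dimensional components.  It is an equivalence by Lemma~\ref{lem:cofiber}, as
in \cite[Theorem A]{Z-ann}.

We now define the other side of the presentation.  We write commuting actions of
$\Gm$ additively, and write $W^\mu$ for the fixed locus of $\mu$.  A tangent
weight is positive if the direction is attracted as $t\to0$.  For a sequence
$\lambda=(\lambda_1,\dots,\lambda_p)$ and a map $\alpha\colon[p']\to[p]$ in
$\Delta$, put
\[(\alpha^*\lambda)_i=\sum_{\alpha(i-1)<j\leq\alpha(i)}\lambda_j
  \quad(1\leq i\leq p'),\qquad
  \lambda_\alpha=\sum_{j>\alpha(p')}\lambda_j.\]
We call $\lambda_\alpha$ the \textsl{tail}.  The tail for a composite
$\alpha\beta$ is $\lambda_\alpha+(\alpha^*\lambda)_\beta$.

\begin{definition}\label{def:Pi}
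  An action $\lambda$ of $\Gm^p$ on a smooth proper variety $W$ is
  \textsl{adapted} if every tangent weight at every geometric fixed point lies
  in $\NN^p\cup-\NN^p$.  Let $\Pi_p$ be the $K$-theory of the groupoid of finite
  sums of symbols $x^ay^b(W,\lambda)$, with $W$ smooth, proper and connected and
  $\lambda$ adapted.  Morphisms are equivariant isomorphisms of the summands,
  and the degree of this symbol is $a+b+\dim W$.  Define
  \begin{equation}\label{eq:operators}
    \alpha^*(W,\lambda)=\sum_F x^{n^+(F)}y^{n^-(F)}(F,\alpha^*\lambda),
  \end{equation}
  where $F$ runs over the components of $W^{\lambda_\alpha}$ and $n^\pm(F)$ are
  the numbers of positive and negative weights of $\lambda_\alpha$ on the normal
  bundle of $F$.
\end{definition}

Every component of the fixed locus of a subtorus contains a geometric fixed point
of $\Gm^p$, and tangent weights are constant along such a component.  Checking at
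these points shows that $\alpha^*\lambda$ is adapted on $F$.  It also shows that
if $\mu$ and $\mu'$ are sums of some of the $\lambda_j$, then
$W^{\mu+\mu'}=W^\mu\cap W^{\mu'}$, and that $n^\pm$ are additive when the fixed
locus is taken in two steps.  Thus $\Pi$ is a simplicial object.  Products of
adapted actions are adapted and \eqref{eq:operators} is multiplicative, so $\Pi$
is a graded $E_\infty$-algebra over $\Sph[x,y]$.  Let $\Pi_\loc$ be obtained by
inverting all $x^i-y^i$.

The rest of the paper rests on the following result, whose proof is completed in
Section~\ref{sec:compare}.

\begin{theorem}\label{thm:presentation}
  There is an equivalence $\Pi_\loc\simeq R_\loc$ of graded $E_\infty$-algebras
  over $\Sph[y]$ which takes $x$ to $\LL$.  On the $0$-simplices given by a
  smooth proper connected $W$ it restricts to the natural map
  $\Sigma^\infty_+B\Aut(W)\to R_{\dim W}\to R_\loc$.
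\end{theorem}

\section{Duality and the quotient by $\LL$}\label{sec:apps}

\begin{theorem}\label{thm:dual}
  The group $\Z/2$ acts on the graded $E_\infty$-ring $R_\loc$.  The generator
  $\DD$ exchanges $\tau$ and $\LL$, and fixes the map
  $\Sigma^\infty_+B\Aut(W)\to R_\loc$ for each smooth proper connected $W$.
\end{theorem}

\begin{proof}
  The rule $x^ay^b(W,\lambda)\mapsto x^by^a(W,-\lambda)$ is an involution of the
  groupoids defining $\Pi$, compatible with sums, products and
  \eqref{eq:operators}.  It fixes the $0$-simplices $W$ and changes the sign of
  $x^i-y^i$, so it acts on $\Pi_\loc$.  Apply Theorem~\ref{thm:presentation}.
\end{proof}

Inverting $\tau$ and $\LL$ and passing to degree zero gives an involution of
$K(\Var_k)[\LL^{-1},(\LL^i-1)^{-1}]$ which takes $[W]$ to $\LL^{-\dim W}[W]$.  On
$\pi_0$, which is Ekedahl's Grothendieck ring of stacks \cite{Eke}, this is
Bittner's duality.

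\begin{theorem}\label{thm:LL}
  For every $j\geq1$ there is an equivalence
  \[K(\Var_k)/\LL^j\ \simeq\ \colim_n\,K(\Var_k^{(n)})/K(\Var_k^{(n-j)}),\]
  where the colimit is taken along multiplication by $\A^1$.  For $j=1$ the
  right-hand side is $\bigvee_{SB}\Sigma^\infty_+B\Bir^\st(X)$, and the
  equivalence has the properties stated in Theorem~\ref{main:LL}.
\end{theorem}

\begin{proof}
  The element $\LL$ acts nilpotently on the homotopy groups of $R/\LL^j$.  On
  this module, inverting all $\LL^i-\tau^i$ is therefore the same as inverting
  $\tau$.  The same holds with $\tau$ and $\LL$ exchanged.  Hence $\DD$ gives an
  equivalence
  \[(R/\LL^j)[\tau^{-1}]\simeq R_\loc/\LL^j\simeq R_\loc/\tau^j
    \simeq(R/\tau^j)[\LL^{-1}].\]
  The degree zero parts of the outer terms are the two spectra in the statement.
  When $j=1$ the second is $\Sigma^\infty_+\colim_n\mathcal B_n$ by
  \eqref{eq:ends}.  The groupoid $\colim_n\mathcal B_n$ has set of components
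  $SB$ and automorphism groups $\Bir^\st(X)$.

  For $j=1$ the middle equivalence is the equivalence of $E_\infty$-rings
  $\Pi_\loc\wedge_{\Sph[x]}\Sph\simeq\Pi_\loc\wedge_{\Sph[y]}\Sph$.  The first of
  these is an $R$-algebra in which $\tau$ is invertible, so its degree zero part
  is an $E_\infty$-algebra over $K(\Var_k)$.  The second is
  $(R/\tau)[\LL^{-1}]$, whose multiplication comes from the product of
  birational types.  Finally, if $\dim W=n$ then $\DD$ takes $\tau^{-n}[W]_n$ to
  $\LL^{-n}[W]_n$, compatibly with $\Aut(W)$.  The latter is the image of
  $W\in\mathcal B_n$ in the colimit.
\end{proof}

Thus the $\LL$-adic quotients of $K(\Var_k)$ are the spectral analogues of the
quotients by virtual dimension which occur in motivic integration.

\begin{corollary}\label{cor:exact}
  The sequence in Corollary~\ref{main:exact} is exact.  In particular, for an
  automorphism $\varphi$ of a smooth proper connected variety $W$, the class
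  $[W,\varphi]$ lies in $\LL K_1(\Var_k)+\Perm_1$ if and only if
  $\varphi\times1$ is a product of commutators in $\Bir(W\times\A^r)$ for some
  $r$.
\end{corollary}

\begin{proof}
  The cofiber sequence and Theorem~\ref{thm:LL} give an exact sequence
  \[0\to K_n(\Var_k)/\LL\to
    \bigoplus_{[X]\in SB}\big(\pi_n\Sph\oplus\pi_n^sB\Bir^\st(X)\big)\to
    \ker\big(\LL\text{ on }K_{n-1}(\Var_k)\big)\to0 .\]
  Since $K_0(\Var_k)\to\Z[SB]$ is surjective, the image of $\Perm_n$ is exactly
  $\bigoplus\pi_n\Sph$.  Divide by this subgroup.  For $n=1$ use
  $\pi_1^sBG=G^{\mathrm{ab}}$ and the last assertion of Theorem~\ref{main:LL}.
\end{proof}

\begin{remark}\label{rem:necessary}
  For $k=\QQ$, no $E_\infty$-automorphism of $R$ or of $R[\tau^{-1},\LL^{-1}]$
  exchanges $\tau$ and $\LL$.  For a class $a\in\pi_0$ of an $E_\infty$-ring, the
  symmetry of $a\cdot a$ defines a class in $\pi_1$.  For $a=\tau$ this class is
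  zero, and for $a=\LL$ it is $[\A^2,\mathrm{swap}]$.  Suppose that
  $\LL^j[\A^2,\mathrm{swap}]=0$ in $K_1(\Var_\QQ)$.  This relation involves
  finitely many varieties and maps, so it holds over $\mathbb F_\ell$ for almost
  all primes $\ell$.  But for $\ell\equiv3\pmod4$ the swap induces an odd
  permutation of $\mathbb F_\ell^{j+2}$, so point counting detects the class.
\end{remark}

\section{Technical preliminaries}\label{sec:technical}

\subsection{Torus actions}

\begin{definition}
  A \textsl{$p$-cone} is a variety $V$ with an action of $\Gm^p$ and an
  invariant morphism $V\to B$ which, Zariski locally on $B$, is the projection
  $B\times\A^r\to B$ with $\Gm^p$ acting diagonally on $\A^r$ by weights in
  $\NN^p\bs\{0\}$.  We identify the \textsl{base} $B$ with the fixed locus.  The
  \textsl{rank} is $r$, and the \textsl{type} is the multiset of weights.
\end{definition}

We use the following known results.
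\begin{itemize}
\item[(T1)] A normal variety with a torus action is covered by invariant affine
  open sets, and has a normal equivariant completion \cite{Sum}.  By functorial
  resolution \cite{Kol}, a smooth one is the complement of an invariant effective
  divisor in a smooth proper one.
\item[(T2)] The fixed locus of a torus in a smooth variety is smooth, and its
  tangent spaces are the fixed parts of the ambient tangent spaces.
\item[(T3)] Let $\Gm^p$ act on a smooth variety $W$, and let $B$ be a component
  of the fixed locus whose normal weights lie in $\NN^p\cup-\NN^p$.  The points
  whose limit as $t\to0$ under $\lambda_1+\dots+\lambda_p$ lies in $B$ form a
  locally closed subvariety $W_B^+$.  It is a $p$-cone over $B$, whose type
  consists of the normal weights in $\NN^p$, and it is open if there are no
  other normal weights.
\end{itemize}
Statement (T3) is the theorem of Bia\l ynicki-Birula \cite{BB,Hes} for the action
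$\lambda_1+\dots+\lambda_p$.  Homogeneous fiber coordinates are obtained by
lifting a homogeneous local basis of the conormal bundle of $B$ in $W_B^+$.  If
$W$ is proper and the action is adapted, then the \textsl{cells} $W_B^+$
partition $W$.  Note also that an invariant open set which contains the limit of
a point contains the point itself.

Let a torus $S$ act on an irreducible variety $Z$, and let $S_Z$ be the identity
component of the kernel of the action.  The \textsl{complexity} of $Z$ is
\[c(Z)=\dim Z-\dim S+\dim S_Z.\]
It is the codimension of a general orbit.  The inequality below is a special case
of a theorem of Vinberg \cite{Vin}.

\begin{lemma}\label{lem:complexity}
  Let $W$ be a smooth irreducible $S$-variety and $Z\subseteq W$ an invariant
  irreducible closed subvariety.  Then $c(Z)\leq c(W)$.  Equality holds for only
  finitely many $Z$, and these are smooth.
\end{lemma}

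\begin{proof}
  Let $F$ be the component of $W^{S_Z}$ containing $Z$.  The torus $S_Z/S_W$
  acts on the normal bundle of $F$ with finite kernel, so
  $\dim S_Z-\dim S_W\leq\codim F$.  Hence
  \[c(Z)\leq\dim F-\dim S+\dim S_Z\leq c(W).\]
  Equality forces $Z=F$, which is smooth.  By (T1) only finitely many subgroups
  of $S$ occur as stabilizers, so there are finitely many such $F$.
\end{proof}

\subsection{Fans}

Let $N$ be a lattice and $L\subseteq N_\RR$ a rational subspace.  By a
\textsl{fan} we mean the preimage $\Phi$ in $N_\RR$ of a finite complete fan in
$N_\RR/L$, so that $L$ is its smallest cone.  For a rational polyhedral cone
$\sigma$ with smallest face $L$, let $Y_\sigma$ be the following pointed
simplicial set.  Its $p$-simplices other than the basepoint are the elements of
$(\sigma\cap N)^p$.  The operator $\alpha$ sends $\lambda$ to $\alpha^*\lambda$
if $\lambda_\alpha\in L$, and to the basepoint otherwise.  Put
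$Y_\Phi=\bigcup_{\sigma\in\Phi}Y_\sigma$.

\begin{lemma}\label{lem:fan}
  \textup{(a)} If $\sigma\neq L$ then $\Sigma^\infty Y_\sigma\simeq0$.

  \textup{(b)} If $\Phi'$ subdivides $\Phi$ and has the same smallest cone, then
  $\Sigma^\infty Y_{\Phi'}\to\Sigma^\infty Y_\Phi$ is an equivalence.
\end{lemma}

\begin{proof}
  (a) The reduced chain complex of $Y_\sigma$ is the bar complex computing
  $\operatorname{Tor}^{\Z[\sigma\cap N]}(\Z,\Z')$.  Here $\sigma\cap N$ acts
  trivially on $\Z$, and $\lambda$ acts on $\Z'$ by $1$ if $\lambda\in L$ and by
  $0$ otherwise.  The ring is commutative, so any $\lambda\notin L$ acts on these
  groups both by $1$ and by $0$.

  (b) Each simplex of $Y_\Phi$ lies in $Y_\sigma$ for a unique smallest $\sigma$,
  so $Y_\Phi$ is the homotopy colimit of the $Y_\sigma$ over the poset $\Phi$.
  By (a), the fiber of $\Sigma^\infty Y_L\to\Sigma^\infty Y_\sigma$ is zero for
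  $\sigma=L$ and is $\Sigma^\infty Y_L$ otherwise.  This gives a cofiber sequence
  \[|\Phi\bs\{L\}|_+\wedge\Sigma^\infty Y_L\to\Sigma^\infty Y_L\to
    \Sigma^\infty Y_\Phi,\]
  natural for subdivisions.  The map $|\Phi'\bs\{L\}|\to|\Phi\bs\{L\}|$ is a
  homotopy equivalence, since it comes from a subdivision of a cell structure on
  the sphere of $N_\RR/L$.
\end{proof}

\section{The $K$-theory of cones}\label{sec:cones}

A piecewise isomorphism of cones is an equivariant isomorphism over the strata of
a stratification of the \emph{base}.

\begin{definition}
  Let $Q_p$ be the $K$-theory of the groupoid of finite sums of symbols
  $x^a[V,\lambda]_n$, where $(V,\lambda)$ is a $p$-cone of dimension at most $n$,
  with piecewise isomorphisms for each $(a,n)$.  This symbol has degree $a+n$.
  For a cone of constant type put
  \[\alpha^*[V,\lambda]_n=x^e\,[V^{\lambda_\alpha},\alpha^*\lambda]_{n-e},
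    \qquad e=\codim V^{\lambda_\alpha}.\]
  The base of the new cone is the fixed locus of $\alpha^*\lambda$ in
  $V^{\lambda_\alpha}$.
\end{definition}

The new base maps to the old one, so these operators respect piecewise
isomorphisms.  As for $\Pi$, they make $Q$ a simplicial graded
$E_\infty$-algebra over $\Sph[x,y]$, where $y$ raises the index $n$.  We have
$Q_0=R[x]:=R\wedge\Sph[x]$, so $Q$ is an $R$-algebra.  The $1$-simplex $[\A^1]_1$
with weight one has faces $\LL$ and $x$.  Hence $x=\LL$ and $y=\tau$ in $\pi_0Q$,
and there is no ambiguity in the notation $Q_\loc$.

\begin{lemma}
  The rule $(W,\lambda)\mapsto\sum_B[W_B^+,\lambda]_{\dim W}$ defines a map
  $q\colon\Pi\to Q$ of simplicial graded $E_\infty$-algebras over $\Sph[x,y]$.
\end{lemma}

\begin{proof}
  The cells of a product are the products of the cells.  Fix an operator
  $\alpha$, and let $F$ be the component of $W^{\lambda_\alpha}$ containing $B$.
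  Since $\lambda$ is adapted, $(W_B^+)^{\lambda_\alpha}=F_B^+$, and this has
  codimension $n^+(F)$ in $W_B^+$.  Also
  $\dim W-n^+(F)=\dim F+n^-(F)$, so the labels on $\alpha^*q$ and $q\alpha^*$
  agree.  The cells $F_B^+$ partition $F$, and each contains the limits of its
  points under $\sum_i(\alpha^*\lambda)_i$.  So they are the restrictions of the
  cells of $(F,\alpha^*\lambda)$ to a stratification of their bases.  The
  resulting piecewise isomorphism is the identity on the points of $F$, so it is
  compatible with composition of operators and with products.
\end{proof}

The goal of this section is to show that $R_\loc\to Q_\loc$ is an equivalence.
For an algebraic group $G$, let $R(G)$ be defined like $R$, using varieties
equipped with a $G$-torsor.  The groups below are iterated extensions of additive
and general linear groups, so all torsors are Zariski locally trivial.  Cones of
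type $\omega$ correspond to torsors under the group $G_\omega$ of automorphisms
of $\A^r$ which commute with the action of type $\omega$.

\begin{proposition}\label{prop:torsor}
  Forgetting the torsor gives an equivalence $R(G_\omega)_\loc\to R_\loc$.
\end{proposition}

\begin{proof}
  Write $G=G_\omega$.  The trivial torsor gives a section $R\to R(G)$, and it
  suffices to show that this is surjective on localized homotopy groups.  The
  group $G$ is the semidirect product of a product of general linear groups with
  the unipotent group of automorphisms tangent to the identity.  Let $D$ be the
  diagonal torus, and let $H\supseteq D$ be the Borel subgroup of automorphisms
  with triangular linear part.  We treat the three maps
  $R\to R(D)\to R(H)\to R(G)$ in turn.

  \textsl{The middle map is an equivalence.}  Filter by dimension.  By
  Lemma~\ref{lem:cofiber} the graded pieces are suspension spectra of groupoids
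  of function fields $F$ with a torsor.  So it is enough to show that
  $D(F)\to H(F)$ is a homology isomorphism.  We use the standard argument with a
  central element (compare \cite{NS}).  Let $U$ be the unipotent radical of $H$.
  The cocharacter $\theta=(M+1,\dots,M+r)$ of $D$, for $M$ large, has weights on
  $\operatorname{Lie}U$ which are nonzero and all of the same sign.  Replacing
  $\theta$ by $-\theta$ if necessary, they are positive.  Then $U(F)$ has a
  finite central series whose quotients are $\QQ$-vector spaces on which
  $\theta(2)$ acts by positive powers of $2$.  The homology of a $\QQ$-vector
  space in positive degrees is its exterior algebra.  By the Hochschild--Serre
  spectral sequence, $\theta(2)-1$ is therefore invertible on $H_i(U(F))$ for
  $i>0$.  As $D(F)$ is abelian, $H_*(D(F);H_i(U(F)))=0$ for $i>0$, which proves
  the claim.

  \textsl{The outer maps are surjective on localized homotopy groups.}  Let
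  $G''\subseteq G'$ be either $1\subseteq D$ or $H\subseteq G$, and let
  $d=\dim G'/G''$.  Consider the $R$-linear endomorphism $\phi$ of $R(G')$ which
  sends $[X,E]_n$ to $[E/G'']_{n+d}$ with the pulled-back torsor.  It factors
  through $R(G'')\to R(G')$, so it suffices to show that $\phi_\loc$ is an
  equivalence.

  Let $\mathcal E$ be the category of pairs $(X,E)$, where a morphism is a
  piecewise morphism $X'\to X$ with a piecewise identification of $E'$ with the
  pullback of $E$.  Let $R_X$ be the graded $K$-theory of varieties over $X$.
  We claim that
  \[R(G')\simeq\colim_{(X,E)\in\mathcal E}R_X.\]
  The category $\mathcal E$ has finite coproducts, so it is sifted, and the
  colimit of the defining $E_\infty$-spaces may be computed in spaces.  There it
  is the category of arrows $Z\to X$ in $\mathcal E$, with morphisms invertible
  on $Z$.  The projection to the groupoid of the $Z$ has the left adjoint
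  $Z\mapsto(Z=Z)$, which proves the claim.

  Now $\phi$ is the colimit of the endomorphisms $Z\mapsto Z\times_XE/G''$ of the
  $R_X$.  Since $E$ is piecewise trivial, each of these is homotopic to
  multiplication by $[G'/G'']_d$.  This class is a power of $\LL-\tau$ in the
  first case, and a product of classes $(\LL^i-\tau^i)/(\LL-\tau)$ in the second.
  So it is a unit in $R_\loc$, and $\phi_\loc$ is a colimit of equivalences.
\end{proof}

\begin{theorem}\label{thm:RQ}
  The map $R_\loc\to Q_\loc$ is an equivalence.
\end{theorem}

\begin{proof}
  The simplicial operators do not increase rank, so $Q$ is filtered by rank.  The
  rank zero part is the constant object $R[x]$.  In the graded piece of rank
  $r\geq1$, an operator either gives zero or leaves the variety and its base
  unchanged and only reindexes the weights.  Sending a cone to its base and its
  type thus gives a simplicial map from this graded piece to $R[x]\wedge Y^r$,
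  with a shift of degree.  Here $Y^r$ is the pointed simplicial set of types of
  rank $r$.  By Proposition~\ref{prop:torsor} this map is an equivalence after
  localization.

  We have $Y^r=(Y^1)^{\wedge r}/\Sigma_r$ and $Y^1=Y_\sigma/Y_0$, where $N=\Z$ and
  $\sigma=\RR_{\geq0}$.  By Lemma~\ref{lem:fan}(a), the edge of weight one gives a
  homology isomorphism $S^1\to Y^1$.  It induces a homotopy equivalence of free
  simplicial abelian groups, and hence of their symmetric powers.  So $Y^r$ has
  the homology of $(S^1)^{\wedge r}/\Sigma_r$, which is contractible for
  $r\geq2$.

  The $1$-simplices $X\times\A^1$ of weight one define a map to $Q$ from the
  cofiber of $x-\LL\colon R[x]\to R[x]$.  We have just shown that this map is an
  equivalence on the localized graded pieces.  Since $x-\LL$ is monic, the
  cofiber is $R$.
\end{proof}

\section{The space of cobordisms}\label{sec:cob}

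Fix a torus $T$ and a smooth irreducible $T$-variety $V$.  Let $\Gamma_r=\Gm^r$
act on $(\PP^1)^r$.  A \textsl{face} of $(\PP^1)^r$ is a product of factors $0$,
$\infty$ and $\PP^1$.  Let $\F_r$ be the poset of faces, embedded in $\F_{r+1}$ by
$P\mapsto P\times0$.

\begin{definition}
  A \textsl{partial model} over $P\in\F_r$ is a smooth $T\times\Gamma_r$-variety
  $U$ containing $V\times P$ as a dense invariant open subvariety.  It is a
  \textsl{model} if it is proper.  For a face $P'\subseteq P$, let $U|P'$ be the
  closure of $V\times P'$ in $U$.
\end{definition}

Let $J$ be the set of coordinates which are constant on $P'$ but not on $P$.  Then
$U|P'$ is a component of the fixed locus of $\Gm^J$, so it is a partial model over
$P'$.  Up to signs, its normal weights are the standard basis vectors.  By (T3)
it has an open neighborhood which is a cone with these weights.  As the weights
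are linearly independent, this neighborhood is canonically the normal bundle, a
direct sum of line bundles indexed by $J$.

Let $\Cob_r(V)$ be the poset of pairs $(P,W)$ with $P\in\F_r$ and $W$ a model over
$P$, taken up to the unique isomorphism which is the identity on $V\times P$.  The
elements below $(P,W)$ are the pairs $(P',W|P')$.

\begin{theorem}\label{thm:cob}
  The poset $\bigcup_r\Cob_r(V)$ is weakly contractible.
\end{theorem}

A \textsl{system} consists of a finite poset $I$, an order-preserving map
$c\mapsto P_c\in\F_r$ which identifies each $I_{\leq c}$ with the poset of faces
of $P_c$, and partial models $U_c$ over $P_c$ with $U_c|P_b=U_b$ for $b\leq c$.

\begin{lemma}\label{lem:extend}
  For every system $(U_c)$ there is a system of models $(W_c)$, on the same poset
  and faces, with $U_c\subseteq W_c$ open.
\end{lemma}

\begin{proof}
  We use induction on the number of $c$ for which $U_c$ is not proper.  Choose a
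  minimal such $c$.  By (T1), write $U_c=W_c\bs D$ with $W_c$ a model and $D$ an
  invariant effective divisor.  For $b<c$ the variety $U_b$ is proper, so
  $W_c|P_b=U_b$ and this subvariety does not meet $D$.

  For each $e$ covering $c$ in $I$, let $L_e$ be the normal bundle of $U_c$ in
  $U_e$.  The coordinate on $\PP^1$ gives a rational eigensection of $L_e$.
  Taking the closure of its divisor extends $L_e$ to an equivariant line bundle
  $\bar L_e$ on $W_c$.  For $d\geq c$ put
  \[N_d=\bigoplus_eL_e\subseteq U_d,\qquad
    \bar N_d=\bigoplus_e\bar L_e(-MD),\qquad
    U_d'=U_d\cup_{N_d}\bar N_d .\]
  The sums are over the $e\leq d$ covering $c$, we identify bundles with their
  total spaces, and $M$ is a large integer independent of $d$.  For all other $d$
  put $U_d'=U_d$.  Note that $U_c'=W_c$, and that only non-proper members of the
  system have been changed.

  We check that $U_d'|P_b=U_b'$ for $b\leq d$, where $d\geq c$.  If $b\geq c$ this
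  holds by construction.  Otherwise $P_b\cap P_c$ is empty or is a face of $P_c$
  other than $P_c$.  The intersection of $V\times P_b$ with $N_d$ lies over
  $V\times(P_b\cap P_c)$, whose closure in $W_c$ misses $D$.  So the closure of
  $V\times P_b$ acquires no new points.

  It remains to show that $U_d'$ is separated when $M$ is large.  Let $\bar U$ be
  a normal equivariant completion of $U_d$, and let $\tilde B$ be the closure of
  $U_c$ in $W_c\times\bar U$.  Since $U_c$ is open in $W_c$ and closed in $U_d$,
  the set $\tilde B\bs U_c$ is both the preimage of $D$ and the preimage of
  $\bar U\bs U_d$.  Cover $\tilde B$ by finitely many affine open sets, each of
  which maps into an invariant affine open set $\Spec A\subseteq\bar U$, and on
  each of which the $\bar L_e$ are trivial and $D$ has an equation $\delta$.

  The part of $N_d$ over such an open set lies in $\Spec A$, because its points
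  have limits there.  Each of finitely many generators $f$ of $A$ thus restricts
  to a polynomial in the fiber coordinates $z_e$ of the $\bar L_e$.  Its constant
  term is regular on the open subset of $\tilde B$, and its other coefficients
  become regular after multiplication by a power of $\delta$.  The fiber
  coordinates of $\bar N_d$ are $z_e/\delta^M$.  For $M$ large, $f$ is therefore
  regular in these coordinates and congruent to its constant term modulo
  $\delta$.  So the inclusion $N_d\to\bar U$ extends to a morphism
  \[h\colon\bar N_d\times_{W_c}\tilde B\to\bar U
    \qquad\text{with}\qquad h^{-1}(U_d)=N_d .\]
  The source of $h$ is proper over $\bar N_d$, so $N_d$ is closed in
  $\bar N_d\times U_d$.  This says that $U_d'$ is separated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cob}]
  The poset is nonempty by (T1).  Let $I\subseteq\Cob_r(V)$ be a finite downward
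  closed subposet, with elements $c=(P_c,W_c)$.  It suffices to show that
  $I\to\Cob_{r+1}(V)$ is nullhomotopic.  We form a system in $(\PP^1)^{r+1}$ with
  the following members, for $c\in I$ and $P\in\F_r$:
  \[\begin{array}{lll}
      \text{index}&\text{face}&\text{partial model}\\ \hline
      (c,0)&P_c\times0&W_c\\
      (c,\PP^1)&P_c\times\PP^1&
        (W_c\times\A^1)\cup(V\times P_c\times\PP^1)\subseteq W_c\times\PP^1\\
      (P,\infty)&P\times\infty&V\times P.
    \end{array}\]
  Its poset $I'$ is generated by the orders on $I$ and $\F_r$ and the relations
  \[(c,0)\leq(c,\PP^1)\geq(P_c,\infty).\]
  These relations give a homotopy from the inclusion $I\to I'$ to a map into
  $\F_r\times\{\infty\}$, which has a largest element.  So $I\to I'$ is
  nullhomotopic.  Lemma~\ref{lem:extend} gives a map of posets
  $I'\to\Cob_{r+1}(V)$, and it extends the inclusion of $I$ because the $W_c$ are
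  already proper.
\end{proof}

\section{Comparison of the two simplicial rings}\label{sec:compare}

In this section we prove the following theorem.

\begin{theorem}\label{thm:q}
  The map $q\colon\Pi\to Q$ is an equivalence after inverting $x-y$.
\end{theorem}

This is a statement about $\Sph[x,y]$-modules, so we ignore products and gradings.
The cobordisms of Section~\ref{sec:cob} raise dimension but preserve complexity.
We therefore add an auxiliary torus and filter by complexity.

\subsection{Adding a torus}

Let $\J$ be the category whose objects are homomorphisms of tori
$\nu\colon S\to T$, and in which a morphism $\nu\to\nu'$ is a factorization
$S\to S'\xrightarrow{\nu'}T'\to T$ of $\nu$.  Let $N$ be the cocharacter lattice
of $S$.  Define $q(\nu)\colon\Pi(\nu)\to Q(\nu)$ as before, with two changes.  All
varieties carry an action of $T$, respected by strata and isomorphisms.  The
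sequence $\lambda$ is an element of $N^p$ and acts through $\nu$.  In simplicial
degree $p$ both spectra are thus wedges indexed by $N^p$.  These constructions are
covariant functors on $\J$.

Put $\nu_r=\nu\times1\colon S\times\Gamma_r\to T\times\Gamma_r$.  Inclusion on the
source and projection on the target give natural morphisms
$\nu=\nu_0\to\nu_1\to\cdots$.  Let $C(\nu)$ be the cofiber of $q(\nu)$ with $x-y$
inverted.

\begin{lemma}\label{lem:reduce}
  If $\colim_rC(\nu_r)\simeq0$ for every $\nu$, then Theorem~\ref{thm:q} holds.
\end{lemma}

\begin{proof}
  We first show that forgetting the $T$-action gives
  $\colim_\J\Pi(\nu)\simeq\Pi$ and $\colim_\J Q(\nu)\simeq Q$.  In simplicial
  degree $p$, either colimit can be rewritten as a colimit over the category of
  diagrams $\Gm^p\to S\to T$, of a functor which depends only on the composite.
  Taking the composite is a functor to the opposite of the category of tori under
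  $\Gm^p$.  It has a left adjoint, given by $S=\Gm^p$, so it is cofinal.  Its
  target has the terminal object $T=\Gm^p$, where the value is $\Pi_p$ or $Q_p$.

  It remains to show that $\colim_\J C(\nu)\simeq0$.  For each $r$ the map
  $\colim_\J C(\nu)\to\colim_\J C(\nu_r)$ has a left inverse, because
  $\nu\to\nu_r$ is a natural transformation of endofunctors of $\J$.  So it is
  injective on homotopy groups.  The colimit over $r$ of the targets is zero by
  hypothesis, and hence so is the source.
\end{proof}

\subsection{The complexity filtration}

Filter $\Pi(\nu)$ by the complexity of $W$ for the action of $S$.  Define the
complexity of a cone $V\to B$ to be the largest value of $c(V|_Z)$, where $Z$ runs
over the $T$-invariant irreducible subvarieties of $B$, and filter $Q(\nu)$
accordingly.  We may always stratify $B$ into smooth irreducible invariant pieces.
By Lemma~\ref{lem:complexity}, the complexity is then the largest complexity of
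the cone over one of the pieces, and it bounds that of every $S$-invariant
irreducible subvariety of $V$.  Hence the simplicial operators and $q(\nu)$
preserve the filtrations.  So do the maps induced by $\nu_r\to\nu_{r+1}$.

Fix $n\geq0$.  In a cone of complexity at most $n$, mark the generic point of $Z$
when $c(V|_Z)=n$.  There are finitely many marked points, by
Lemma~\ref{lem:complexity}.  Call the germ of the cone at such a point an
\textsl{atom}.  Thus an atom is a smooth irreducible $T$-equivariant cone
$(V,\lambda)$ of complexity $n$, taken up to shrinking its base.  By
Lemma~\ref{lem:cofiber},
\[A(\nu):=\gr_nQ(\nu)\]
is in each simplicial degree the free $\Sph[x,y]$-module on the groupoid of atoms.
The atoms of $\alpha^*V$ lie over marked points of $V$, so this description is
compatible with the operators.  They have the form
\begin{equation}\label{eq:atoms}
  \alpha^*(V,\lambda)=\sum_{V'}x^{a(V')}y^{b(V')}(V',\alpha^*\lambda),
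\end{equation}
where each $V'$ is an invariant irreducible locally closed subvariety of $V$ of
complexity $n$.

For an atom $V$, let $\Cob_r(V)$ be the union of the posets of
Section~\ref{sec:cob} over all shrinkings of the base.  This union is filtered, so
Theorem~\ref{thm:cob} still applies.  Let $(P,W)\in\Cob_r(V)$ and let $V'$ be as in
\eqref{eq:atoms}.  Both $W$ and the closure of $V'\times P$ in $W$ have complexity
$n$ for $S\times\Gamma_r$.  By Lemma~\ref{lem:complexity} this closure is smooth.
Taking closures therefore gives maps of posets
\begin{equation}\label{eq:restrict}
  \Cob_r(V)\to\Cob_r(V'),
\end{equation}
compatible with composition.  This is the reason for passing to the graded pieces:
in $Q$ itself the closures of strata may be singular.

Let $\hat A(\nu)$ be the simplicial $\Sph[x,y]$-module which in each degree is free
on the groupoid of atoms $V$ equipped with a model $W\in\Cob_0(V)$.  Its operators
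are given by \eqref{eq:atoms} and \eqref{eq:restrict}.  If $W$ is smooth and proper
of complexity $n$, every atom of $q(W,\lambda)$ has its closure in $W$ as a model.
So $\gr_nq(\nu)$ factors as
\[\gr_n\Pi(\nu)\to\hat A(\nu)\to A(\nu).\]

\begin{proposition}\label{prop:first}
  The map $\gr_n\Pi(\nu)\to\hat A(\nu)$ is an equivalence.
\end{proposition}

\begin{proof}
  Let $W$ be a smooth proper connected $T$-variety of complexity $n$.  We first
  determine the $\lambda\in N^p$ for which $W$ is a model of an atom $(V,\lambda)$.
  Such an atom is unique, since it is the germ of the open cell.  We claim that it
  exists exactly when the orbit map $\Gm^p\to W$ of the generic point $w$ extends
  to $\A^p$, over the field $k(W)$.  Necessity is clear.  Conversely, if the map
  extends, choose an invariant affine open set containing the image of the
  origin.  It contains the image of $\A^p$.  A nonzero homogeneous function on it
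  does not vanish at $w$, so its weight is in $\NN^p$.  Hence all tangent weights
  at the image of the origin are in $\NN^p$, and (T3) gives an open cone.

  Let $L\subseteq N_\RR$ be spanned by the cocharacters acting trivially on $W$.
  The normalization of the closure of the $S$-orbit of $w$ is a complete toric
  variety.  It defines a fan $\Phi$ with smallest cone $L$, and the condition above
  says that $\lambda_1,\dots,\lambda_p$ lie in a common cone of $\Phi$.  On the
  other hand, $\lambda$ is adapted exactly when its terms lie in a common cone of
  the fan $\Phi'$ cut out by the tangent weights at the fixed points of $S$.  The
  smallest cone of $\Phi'$ is also $L$.  An adapted sequence has an open cell, so
  $\Phi'$ subdivides $\Phi$.

  Now filter both spectra by $\dim W$.  In the graded pieces, on either side,
  $\alpha$ sends $(W,\lambda)$ to $(W,\alpha^*\lambda)$ if $\lambda_\alpha\in L$ and
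  to zero otherwise.  The map between them keeps only the atom of the open cell.
  It is therefore a wedge, over the isomorphism classes of $W$, of the maps
  \[\Sph[x,y]\wedge B\Aut^T(W)_+\wedge Y_{\Phi'}\to
    \Sph[x,y]\wedge B\Aut^T(W)_+\wedge Y_\Phi ,\]
  where $\Aut^T$ denotes equivariant automorphisms.  These are equivalences by
  Lemma~\ref{lem:fan}(b).
\end{proof}

\subsection{Forgetting the model}

Let $P\in\F_r$.  Call a sequence $\mu=(\mu_1,\dots,\mu_p)$ of cocharacters of
$\Gamma_r$ \textsl{elementary} for $P$ if for each coordinate $j$ at most one
$\mu_i$ has nonzero $j$-th entry, this entry is $\pm1$, and it occurs only if the
$j$-th factor of $P$ is $\PP^1$.  Such a sequence is adapted.  Let $E(P)$ be the
simplicial $\Sph[x,y]$-module which is free in degree $p$ on the set of pairs
$(P',\mu)$, with $P'\subseteq P$ a face and $\mu$ elementary for $P'$.  The
operators are given by \eqref{eq:operators}.  Write $E_r=E((\PP^1)^r)$.

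\begin{lemma}\label{lem:E}
  For $P'\subseteq P$, the map $E(P')\to E(P)$ is an equivalence after inverting
  $x-y$.
\end{lemma}

\begin{proof}
  The module $E(P)$ is the smash product over $\Sph[x,y]$ of the modules attached to
  the factors of $P$.  So it suffices to treat $0\in\PP^1$ and $\infty\in\PP^1$.
  The nondegenerate simplices of $E(\PP^1)$ are the three vertices $[0]$,
  $[\infty]$, $[\PP^1]$ and two edges, with boundaries
  \[[\PP^1]-x[0]-y[\infty]\qquad\text{and}\qquad[\PP^1]-y[0]-x[\infty].\]
  After dividing by $[0]$ or by $[\infty]$, the boundary map has determinant
  $\pm(x-y)$.
\end{proof}

\begin{proposition}\label{prop:second}
  The map $\colim_r\hat A(\nu_r)\to\colim_rA(\nu_r)$ is an equivalence after
  inverting $x-y$.
\end{proposition}

\begin{proof}
  Define a bisimplicial $\Sph[x,y]$-module $Z_r$ as follows.  In bidegree $(p,p')$ it
  is free on the groupoid whose objects consist of an atom $(V,\lambda)$ for $\nu$
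  with $\lambda\in N^p$, an element $(P,W)\in\Cob_r(V)$, and a sequence $\mu$ of
  length $p'$ which is elementary for $P$.  Operators in the first direction act on
  $(V,\lambda)$ by \eqref{eq:atoms}, and those in the second act on $(P,\mu)$ by
  \eqref{eq:operators}.  In both cases $W$ is replaced by the appropriate closure.
  Forgetting $W$ gives a map
  \[\pi_r\colon Z_r\to A(\nu)\wedge_{\Sph[x,y]}E_r .\]

  We claim that $\colim_r\pi_r$ is an equivalence after inverting $x-y$.  Fix $p$.
  The source and target of $\pi_r$ are then colimits over the groupoid of atoms,
  and at an atom $V$ the map is
  \[\colim_{(P,W)\in\Cob_r(V)}E(P)\to\colim_{P\in\F_r}E(P)=E_r .\]
  Here the strict colimits are homotopy colimits, since in each simplicial degree
  both diagrams are free.  By Lemma~\ref{lem:E}, after inverting $x-y$ both
  diagrams send all arrows to equivalences.  In the limit over $r$ both indexing
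  posets are weakly contractible, the first by Theorem~\ref{thm:cob}.  So each
  colimit is equivalent to any one of its terms, which proves the claim.

  Now pass to the diagonal of $Z_r$.  Given $(V,\lambda)$ and $(P,\mu)$ of the same
  simplicial degree, form the product of $V$ with the cell decomposition
  $q(P,\mu)$.  This is a sum of cones for $\nu_r$ of complexity at most $n$, with
  sequence $(\lambda_i,\mu_i)_i$.  Its atoms are the products of $V$ with the parts
  of the cells lying over the $\Gamma_r$-orbits in their bases.  Since $q$ and
  products commute with the operators, we obtain a simplicial map
  $A(\nu)\wedge_{\Sph[x,y]}E_r\to A(\nu_r)$.  If a model $W\supseteq V\times P$ is
  given, each of these atoms has complexity $n$, so its closure in $W$ is a model
  by Lemma~\ref{lem:complexity}.  This gives a commutative diagram
  \[\begin{array}{ccccc}
      \hat A(\nu)&\longrightarrow&Z_r&\longrightarrow&\hat A(\nu_r)\\[2pt]
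      \big\downarrow&&\phantom{\scriptstyle\pi_r}\big\downarrow{\scriptstyle\pi_r}
        &&\big\downarrow\\[2pt]
      A(\nu)&\longrightarrow&A(\nu)\wedge_{\Sph[x,y]}E_r&\longrightarrow&A(\nu_r).
    \end{array}\]
  The maps on the left are given by the face $P=(0,\dots,0)$, and the horizontal
  composites are those induced by $\nu\to\nu_r$.

  Invert $x-y$ and take vertical cofibers.  By the claim, every homotopy class of
  the left cofiber dies in the middle one for $r$ large, and hence also in the
  right one.  Applying this with each $\nu_{r'}$ in place of $\nu$ shows that the
  colimit of the cofibers is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:q}]
  The complexity filtration on $\colim_rC(\nu_r)$ is exhaustive and begins at
  $n=0$.  Its graded pieces vanish by Propositions~\ref{prop:first} and
  \ref{prop:second}.  Now apply Lemma~\ref{lem:reduce}.
\end{proof}

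\begin{proof}[Proof of Theorem~\ref{thm:presentation}]
  By Theorems~\ref{thm:q} and \ref{thm:RQ}, the maps
  \[\Pi_\loc\xrightarrow{\ q\ }Q_\loc\longleftarrow R_\loc\]
  are equivalences of graded $E_\infty$-algebras over $\Sph[y]$.  We have $x=\LL$ in
  $\pi_0Q$.  On $0$-simplices $q$ takes $W$ to $[W]_{\dim W}$, which lies in
  $R\subseteq Q_0$, compatibly with automorphisms.
\end{proof}

\end{document}
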